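\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\uS}{\mathbb{S}^{n-1}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The dual Minkowski problem in high dimensions]{Uniqueness thresholds for the dual Minkowski problem in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dual Minkowski problem with constant data is studied in $\R^n$ for large $n$, without any symmetry assumption. The largest interval of indices $q$ around $n$ on which the ball is the only solution is shown to begin exactly at $n-1$ and to end at $n+(1+o(1))\sqrt{8n/\pi}$. A second interval of uniqueness, of length at least $cn/\log^2n$, is found below $n-2$. In contrast with the planar case, uniqueness fails for every $0<q\le n-Cn/\log n$.
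\end{abstract}

\maketitle

\section{Introduction}

The dual Minkowski problem of Huang-Lutwak-Yang-Zhang \cite{HLYZ} is to find a convex body $K\subset\R^n$, with the origin in its interior, whose $q$-th dual curvature measure is prescribed. For constant data, the support function $h$ of $K$ satisfies
\begin{equation}\label{dMP}
h\,(|\nabla h|^2+h^2)^{\frac{q-n}{2}}\det(\nabla^2h+hI)=1\quad\text{on }\ \uS .
\end{equation}
A solution will always mean a positive support function. It is then smooth, and $\nabla^2h+hI>0$; see \cite{BF}. The basic question is for which $q$ the constant $h\equiv1$ is the only solution.

Uniqueness is due to Zhao \cite{Zha} for $q<0$ and, up to dilation, to Alexandrov \cite{Ale} for $q=0$. The case $q=n$ is Firey's problem, solved by Andrews \cite{And} for $n=3$ and by Brendle-Choi-Daskalopoulos \cite{BCD} in general. B\"or\"oczky-Chen-Liu-Saroglou \cite{BCLS} extended it to $|q-n|<\varepsilon(n)$, with an unspecified $\varepsilon(n)>0$. Among even solutions, uniqueness for $0<q<n$ was proved by Chen-Huang-Zhao \cite{CHZ}; see also Ivaki-Milman \cite{IM}. Hu-Ivaki \cite{HI} removed the symmetry assumption for the $L_p$ version of Eq. \eqref{dMP} in a range with $p\le-1$, which does not include our case $p=0$. In the other direction, Chen-Chen-Li \cite{CCL} found non-constant solutions for $q>2n$, where the ball is unstable among even bodies. Xiong-Yang \cite{XY} obtained nonuniqueness for all $q>n$, but for suitably chosen data.

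In the plane the answer is known. Liu-Lu \cite{LL} proved that, for $q>0$, uniqueness holds exactly when $1\le q\le4$; see Li-Wan \cite{LW} and Tao \cite{Tao} for the full planar classification. The linearization of Eq. \eqref{dMP} at the ball is $\Delta+q$, and the first two positive eigenvalues of $-\Delta$ are $n-1$ and $2n$. So the planar result suggests the interval $[n-1,2n]$. We show that in high dimensions the left endpoint is correct, while the right one is not.

\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ with the following property. For $\delta\in(0,1)$ and $n\ge n_0(\delta)$, Eq. \eqref{dMP} has only the constant solution in each of the cases

\textup{(a)} $n-1\le q\le n+(1-\delta)\sqrt{8n/\pi}$;

\textup{(b)} $n-cn/\log^2n\le q\le n-2-\delta$.
\end{theorem}

\begin{theorem}\label{thm2}
There is an absolute constant $C_0$ with the following property. Let $\delta\in(0,1)$ and $n\ge n_0(\delta)$.

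\textup{(a)} When $q\ge n+(1+\delta)\sqrt{8n/\pi}$, Eq. \eqref{dMP} has a non-constant even solution.

\textup{(b)} When $0<q\le n-C_0n/\log n$, Eq. \eqref{dMP} has a non-even solution.
\end{theorem}

Thus, for positive $q$, uniqueness is possible only when $q=(1+o(1))n$. The two theorems also locate the interval of uniqueness around Firey's case.

\begin{theorem}\label{thm3}
For large $n$, the largest interval containing $q=n$ on which Eq. \eqref{dMP} has a unique solution has left endpoint $n-1$, which belongs to it, and right endpoint $n+(1+o(1))\sqrt{8n/\pi}$.
\end{theorem}

Only the sharpness of $n-1$ needs a comment. On functions of $x\cdot e$, with $e\in\uS$ fixed, the kernel of $\Delta+n-1$ is spanned by $x\cdot e$, which is not in the range of this operator. The theorem on bifurcation from a simple eigenvalue \cite{CR} therefore gives non-constant solutions with $q$ arbitrarily close to $n-1$. By Theorem \ref{thm1}(a), they have $q<n-1$.

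Our proofs give no explicit value of $n_0(\delta)$, so they say nothing in low dimensions. We also do not treat the gaps between the ranges of Theorems \ref{thm1} and \ref{thm2}. The number $n-2$ appears for a reason: at $q=n-2$, a ball with the origin on its boundary satisfies Eq. \eqref{dMP} away from one point.

The proof of Theorem \ref{thm1} uses integral estimates only. The first difficulty is that the origin may be very close to $\partial K$. In Sections \ref{sec2} and \ref{sec3} we overcome it with the reverse logarithmic Sobolev inequality of Artstein-Avidan, Klartag, Sch\"utt and Werner \cite{AKSW}, and then bound the diameter with Berg's kernel \cite{Ber}. In Section \ref{sec4}, an $L^1$ Poincar\'e inequality of Maurey-Pisier type \cite{Pis} produces the constant $\sqrt{8/\pi}$. The endpoint $q=n-1$ requires a third-order expansion, for which we use an inequality of Hu-Ivaki \cite{HI}, based on the method of \cite{IM}. Theorem \ref{thm2} is proved in Sections \ref{sec5}--\ref{sec7}, mainly by shooting.

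\section{Some integral identities and inequalities}\label{sec2}

Throughout the paper, $N=n-1$ and $\alpha=n-q$. We write $\PP$ for the uniform probability measure on $\uS$, $\E$ for its mean, $\|\cdot\|_p$ for its $L^p$ norms, and $\E(f;\Sigma)=\E(f\mathbf 1_\Sigma)$. Unless stated otherwise, $c$ and $C$ are positive constants independent of $n$.

We use the identity $\E\nabla f=N\E(fx)$ and the Poincar\'e inequality $N\|f-\E f\|_2^2\le\E|\nabla f|^2$. The spherical isoperimetric inequality and the coarea formula give, for Lipschitz $f\ge0$,
\begin{equation}\label{iso}
\sqrt{n\log(1/p)}\;\E f\le C\,\E|\nabla f|\quad\text{if }\ \PP(f>0)\le p\le\tfrac12 .
\end{equation}

In this section $n$ is large, $q>1$, and $h$ is a solution. Put
\begin{gather*}
A=\nabla^2h+hI,\quad X=\nabla h+hx,\quad \rho=|X|,\quad \lambda=(\det A)^{1/N}=(\rho^\alpha/h)^{1/N},\\
L=\max h=\max\rho,\quad w=\E h,\quad z=\E X,\quad \sigma^2=\E|\nabla h|^2 .
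\end{gather*}
Then $\dd X=A$, $\nabla\rho=A\nabla h/\rho$, $z=n\E(hx)$ and $\E\nabla h=\frac Nnz$. Also $h\ge L\,x\cdot e_0$ for some unit vector $e_0$.

\begin{lemma}
We have
\begin{gather}
\E\rho^{-q}=1,\label{mass}\\
\Bigl(1-\frac\alpha N\Bigr)\E\frac{\nabla h}{h^2}=\alpha\,\E\frac X{\rho^2},\label{trans}\\
\E\frac{\rho^j}\lambda\le\E\Bigl[\frac{\rho^j}h\Bigl(1+\frac{j-\alpha}N\,\frac{|\nabla h|^2}{\rho^2}\Bigr)\Bigr],\quad j=0,1.\label{amgm}
\end{gather}
In particular $L\ge1$, $\E\log\rho\ge0$, and $\PP(\rho<r)\le r^q$.
\end{lemma}

\begin{proof}
The diffeomorphism $x\mapsto X/\rho$ of $\uS$ has Jacobian $h\rho^{-n}\det A=\rho^{-q}$. This gives \eqref{mass}.

By the divergence theorem, the integral over $\partial K$ of $|y|^{-\alpha}$ times the outer normal equals $-\alpha\int_K|y|^{-\alpha-2}y\dd y$. In polar coordinates this reads
\[
\E(x/h)=-\frac{\alpha}{N-\alpha}\E(X/\rho^2).
\]
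Since $N\E(x/h)=-\E(\nabla h/h^2)$, we obtain \eqref{trans}.

The cofactor matrix $U$ of $A$ is divergence free, so
\[
\operatorname{div}(\rho^{j-\alpha}U\nabla h)=\frac{\rho^j}h\Bigl(N-h\tr A^{-1}+(j-\alpha)\frac{|\nabla h|^2}{\rho^2}\Bigr).
\]
Integrating and using $\tr A^{-1}\ge N/\lambda$, we obtain \eqref{amgm}.
\end{proof}

\begin{lemma}\label{lemBerg}
Let $R=\max(h-z\cdot x)$. Then $|z|\le R$, $L\le2R$, and for $0<\lambda_0\le1$,
\[
R\le\lambda_0+C\sqrt n\,(w-\lambda_0)_++Cn^{5/2}\,\PP(\lambda<\lambda_0)^{\frac1{2N}} .
\]
\end{lemma}

\begin{proof}
The first two claims hold because $0\in K\subset B(z,R)$. Fix $e\in\uS$ and let $t=x\cdot e$. We use Berg's kernel \cite{Ber} in the form
\begin{gather*}
G(t)=G_0-\int_0^t(t-s)k(s)\dd s,\qquad G_0=\frac{k(0)}N\le\frac C{\sqrt n},\\
k(s)=n(1-s^2)^{-\frac{N+2}2}\int_{-1}^s(1-u^2)^{\frac N2}\dd u .
\end{gather*}
It satisfies $(1-t^2)G''-NtG'+NG=-nt$, since both sides agree at $0$ and have the same derivative. So $\Delta G+NG=-nt$ on $\uS\setminus\{e\}$, and $G$ has a pole of order $N-2$ at $e$. Green's formula gives $\E[G(\Delta v+Nv)]=c_nv(e)-n\E(tv)$ for smooth $v$. Taking $v=t$ gives $c_n=1$, and then $v=1$ gives $N\E G=1$. For $v=h$ we get
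\[
h(e)-z\cdot e=\lambda_0+NG_0(w-\lambda_0)-\E[(G_0-G)(\tr A-N\lambda_0)].
\]
Since $G\le G_0$ and $\tr A\ge N\lambda$, the last term, with its sign, is at most $N\E(G_0-G;\lambda<\lambda_0)$.

We have $k(s)\le n$ for $s\le0$, and $k(s)\le2n(1-s^2)^{-(N+2)/2}$ for $s\ge0$. Hence $G_0-G\le\pi n(1-t^2)^{-(N-1)/2}$. The density of $t$ is at most $C\sqrt n(1-t^2)^{N/2-1}$, so $\|G_0-G\|_{2N/(2N-1)}\le Cn^{3/2}$. H\"older's inequality finishes the proof.
\end{proof}

The reverse logarithmic Sobolev inequality \cite{AKSW}, in the form without smoothness assumptions proved in \cite{CFG}, states that every convex $\psi$ on $\R^n$ with $\int e^{-\psi}=1$ satisfies
\begin{equation}\label{rls}
\int e^{-\psi}\log\det D^2\psi\le n\log(2\pi e)-2\int\psi e^{-\psi}.
\end{equation}
Extend $h$ to a $1$-homogeneous function, and for $s>0$ let
\[
Z(s)=(2\pi)^{-\frac n2}\int_{\R^n}e^{-|y|^2/2-s\sqrt n\,h(y)}\dd y,\qquad\Gamma(s)=-\frac1n\log Z(s).
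\]
Clearly $\Gamma,\Gamma'\ge0$. Restricting the integral to $|y|\le\sqrt n$ gives
\begin{equation}\label{Zlow}
Z(s)\ge\tfrac13e^{-ns\tau}\,\PP(h<\tau),\quad\forall\,\tau>0 .
\end{equation}

\begin{lemma}\label{lemZ}
If $p:=1-\PP(\lambda<\lambda_0)/Z(s)>0$, then
\[
2\Gamma(s)-s\Gamma'(s)\ge\frac Nn\,p\log(1+s\lambda_0p).
\]
\end{lemma}

\begin{proof}
Let $e^{-\psi}$ be the probability density proportional to the integrand of $Z(s)$, and let $\E_s$ be its mean. The identity $\E_s(y\cdot D\psi)=n$ says $\E_s|y|^2+ns\Gamma'=n$. Hence the right hand side of \eqref{rls} equals $n(2\Gamma-s\Gamma')$, and $\E_s|y|\le\sqrt n$.

By Minkowski's determinant inequality, $\det D^2\psi\ge(1+s\sqrt n\,\lambda/|y|)^N$. The cone over $\{\lambda\ge\lambda_0\}$ has $e^{-\psi}$-measure at least $p$, so the conditional mean of $|y|$ on it is at most $\sqrt n/p$. Now apply Jensen's inequality to the convex decreasing function $u\mapsto\log(1+s\sqrt n\,\lambda_0/u)$.
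\end{proof}

\section{Estimates in high dimensions}\label{sec3}

In this section we consider a sequence of non-constant solutions with
\begin{equation}\label{range}
n\to\infty,\qquad\alpha\ge-2\sqrt n,\qquad\alpha=o(n/\log^2n).
\end{equation}
The index is omitted, and statements are meant for large $n$. Put $\gamma=(1+|\alpha|)/N$, so that $\gamma\log n\to0$. Since $\lambda\ge\rho^{(\alpha-1)/N}$, we have
\begin{equation}\label{lam}
\PP\bigl(\lambda<(r/L)^\gamma\bigr)\le\PP(\rho<r)\le r^q,\quad\forall\,0<r\le1 .
\end{equation}

\begin{lemma}\label{lem31}
$L\le n^4$ and $\|1/h\|_{N/16}\le C$.
\end{lemma}

\begin{proof}
Let $s\ge2$ and $\lambda_0=(sL)^{-\gamma}$. By \eqref{lam}, either $Z(s)\le2s^{-q}$, or Lemma \ref{lemZ} applies with $p\ge\frac12$. In both cases $Z(s)\le(4L^{2\gamma}/s)^{N/8}$. Taking $s=1/\tau$ in \eqref{Zlow}, we get $\PP(h<\tau)\le(CL^{2\gamma}\tau)^{N/8}$ for $\tau\le\frac12$. Therefore $\|1/h\|_{N/16}\le CL^{2\gamma}$.

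Testing $\Delta h+Nh\ge0$ with $\min(h,\tau)$ gives $\E(\rho^2;h<\tau)\le n\tau L$ for every $\tau>0$. With $\tau=L^{1/3}$,
\[
\E(\rho/h)\le L/\tau+\|1/h\|_2\sqrt{n\tau L}\le C\sqrt n\,L^{\frac23+2\gamma}.
\]
If $L\ge\sqrt n$, then $h\ge L\,x\cdot e_0$ gives $\E(\rho/\lambda)\ge\E h^{1+(1-\alpha)/N}\ge c(L/\sqrt n)^{1-\gamma}$. So \eqref{amgm} with $j=1$ yields $L^{1/3-3\gamma}\le Cn$. Hence $L\le n^4$ and $L^\gamma\to1$.
\end{proof}

\begin{lemma}\label{lem32}
$\E|1/h-1|\to0$, $L=o(\sqrt n)$, and $w\to1$.
\end{lemma}

\begin{proof}
Suppose that $\PP(h<1-\eta)\ge\eta$ along a subsequence, for some $\eta>0$. By \eqref{Zlow}, $\Gamma(s)\le(1-\eta)s+o(1)$ uniformly in $s$. Take $\lambda_0=n^{-5\gamma}\to1$. By \eqref{lam}, $\PP(\lambda<\lambda_0)\le n^{-q}$, so $p\to1$ in Lemma \ref{lemZ}, uniformly for bounded $s$. Thus
\[
-(\Gamma/s^2)'\ge(1-o(1))s^{-3}\log(1+s).
\]
Integrate over $[s,S]$, and let first $n$ and then $S$ tend to infinity. We obtain $1-\eta\ge s\int_s^\infty u^{-3}\log(1+u)\dd u$. This is false for small $s$, as the right hand side tends to $1$.

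Together with Lemma \ref{lem31}, this shows $\E(1/h-1)_+\to0$. On $\{h\ge\frac12\}$ we have $|\log\lambda|\le C\gamma\log n\to0$. So \eqref{amgm} with $j=0$ gives $\liminf\E(1/h)\ge1$, and the first claim follows.

In particular $\PP(L\,x\cdot e_0>2)\to0$, which means $L=o(\sqrt n)$. Finally $\|h-w\|_2\le L/\sqrt N\to0$, so $w\to1$.
\end{proof}

Since $\sigma$ may be arbitrarily small, we need to measure the tails of $h$ against $\sigma$.

\begin{lemma}\label{lem33}
For each fixed $\eta>0$,
\begin{gather}
\E(h^{-2};h<w/2)\le C\bigl[\PP(h<w/2)+n^{-2}\min(\sigma,1)^4\bigr],\label{tail1}\\
n\,\E(h^2+h^{-2};|h-w|>\eta)=o(\sigma^2).\label{tail2}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{tail1} we may assume $\min h<w/2$. If $L\le3$, then $h<3w/4$ on a cap of radius $1/20$. If $L>3$, then $h>2$ where $x\cdot e_0>2/3$. In both cases $\sigma^2\ge\|h-w\|_2^2\ge c^n$. So the bracket in \eqref{tail1}, call it $p$, is at least $c^n$ with a smaller $c$. By H\"older's inequality and Lemma \ref{lem31}, the left hand side is at most $Cp^{1-32/N}\le Cp$.

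The function $f=(|h-w|-\eta/2)_+$ has $\PP(f>0)\to0$. Applying \eqref{iso} to $f^2$ gives $n\E f^2=o(\sigma^2)$. Hence $n\E(1+h^2;|h-w|>\eta)=o(\sigma^2)$ for every $\eta$. With \eqref{tail1}, this proves \eqref{tail2}.
\end{proof}

Define
\[
\nu=\tr(A/w)-N-\log\det(A/w),\qquad J=w\,\E\frac{|\nabla h|^2}{\rho^2h}.
\]
Note that $\nu=\sum_i(\mu_i-1-\log\mu_i)\ge0$, where $\mu_i$ are the eigenvalues of $A/w$. By Lemma \ref{lem31} and \eqref{tail2}, $J\le C\min(1,\sigma^2)$.

\begin{lemma}\label{lem34}
$\E\nu+\alpha J\le2\sigma^2$.
\end{lemma}

\begin{proof}
Since $\E\tr A=Nw$, we have $\E\nu=N\E\log(w/\lambda)$. By Jensen's inequality and \eqref{amgm} with $j=0$,
\[
\E\nu\le N\log\Bigl(1+\E\frac{(h-w)^2}{hw}-\frac{\alpha J}N\Bigr)\le N\,\E\frac{(h-w)^2}{hw}-\alpha J .
\]
Use the Poincar\'e inequality on $\{h\ge\frac34\}$ and \eqref{tail2} on its complement.
\end{proof}

\begin{lemma}\label{lem35}
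$L$ is bounded, and $\alpha$ is bounded from above. If $\alpha\ge0$, then $|z|\le1+o(1)$.
\end{lemma}

\begin{proof}
We use $N\log w=\E\nu+\alpha\E\log\rho-\E\log h$, where $-\E\log h\le C$.

Let $\alpha\le0$. Lemma \ref{lem34} gives $w-1\le C(L^2+|\alpha|)/n$. Moreover $\lambda\ge\lambda_0:=L^{-\gamma}$ everywhere. By Lemma \ref{lemBerg},
\[
L\le2+\frac C{\sqrt n}\bigl(L^2+(1+|\alpha|)(1+\log L)\bigr)\le C+o(L)+C\log L .
\]
So $L$ is bounded.

Let $\alpha\ge0$. Now $w-1\le C(L^2+\alpha\log n)/n$. For $\lambda_0=n^{-16\gamma}$, \eqref{lam} gives $\PP(\lambda<\lambda_0)\le n^{-12q}$. By Lemma \ref{lemBerg},
\begin{equation}\label{R}
\max(|z|,L/2)\le1+o(1)+C\bigl(L^2+\alpha\log n\bigr)/\sqrt n .
\end{equation}
Suppose that $\alpha\to\infty$ along a subsequence. Then \eqref{R}, \eqref{range} and $L=o(\sqrt n)$ give $L^2=o(\alpha)$. Testing $\Delta h+Nh\ge0$ with $(h-2)_+$ and using \eqref{tail2}, we get $\E(|\nabla h|^2;h>2)=o(\sigma^2)$. Hence $J\ge\sigma^2/(3L^2)$. Since $\sigma>0$, this contradicts Lemma \ref{lem34}. So $\alpha$ is bounded, and the other claims follow from \eqref{R}.
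\end{proof}

\section{The case of $q$ near $n$}\label{sec4}

To prove Theorem \ref{thm1}, it suffices to exclude, for each fixed $\delta$, a sequence of non-constant solutions satisfying \eqref{range} and one of the conditions
\begin{equation}\label{cases}
-(1-\delta)\sqrt{8n/\pi}\le\alpha\le1\qquad\text{or}\qquad\alpha\ge2+\delta .
\end{equation}
Indeed, the range $\alpha\ge3$ then determines the absolute constant $c$, and the remaining ranges determine $n_0(\delta)$.

Consider such a sequence. By Lemma \ref{lem35}, we may assume that $\alpha$ is bounded or tends to $-\infty$. We replace $h$ by $h/w$. Then $w=1$, and Eq. \eqref{dMP} holds up to a constant factor. This does not affect \eqref{trans}, $\nu$ or $J$, and the other quantities change by factors $1+o(1)$. Put
\[
\beta=\max(-\alpha,0),\qquad Y=X-x-z .
\]
Then $\E Y=0$, $|Y|\le C$ and $\dd Y=A-I$. Moreover $\|h-1\|_2\le\sigma/\sqrt N$, and
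\begin{gather}
\E|Y|^2+|z|^2=\sigma^2+\|h-1\|_2^2=(1+o(1))\sigma^2,\label{split}\\
\E\nu\le\beta J+3\sigma^2\le C\sqrt n\,\sigma^2.\label{nu}
\end{gather}

\begin{lemma}\label{lem41}
For each fixed $\eta>0$, there are $Y_1,Y_2\ge0$ with $|Y|\le Y_1+Y_2$ and
\[
\E Y_1\le(1+\eta)\sqrt{\frac\pi{2n}}\;\E\nu,\qquad\E Y_2^2\le\frac{C_\eta}n\,\E\nu .
\]
\end{lemma}

\begin{proof}
Write $A-I=M_1+M_2$, where $M_1$ is the spectral part belonging to the eigenvalues larger than a constant. If this constant is large in terms of $\eta$, then $M_1\ge0$, $\tr M_1\le(1+\eta/2)\nu$, and $\tr M_2^2\le C_\eta\nu$.

Let $Y_j(x)$ be the mean over $y\in\uS$ of the integral of $|M_j\xi|$ along the shortest geodesic from $x$ to $y$, where $\xi$ is its unit tangent. Since $\E Y=0$, we have $|Y|\le Y_1+Y_2$.

The mean length of these geodesics is $\pi/2$. By rotation invariance, the mean over $x,y$ of the integral of any function along them is $\pi/2$ times its mean over the unit tangent bundle. At each point, the mean of $|M_2\xi|^2$ is $\tr M_2^2/N$. By the triangle inequality, the mean of $|M_1\xi|$ is at most $\tr M_1$ times the mean of $|\xi_1|$, and the latter is $(1+o(1))\sqrt{2/(\pi n)}$. Both bounds follow, the second after the Cauchy-Schwarz inequality.
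\end{proof}

\begin{lemma}
$\sigma\to0$.
\end{lemma}

\begin{proof}
We first show $\E|Y|\to0$. For bounded $\alpha$, this is immediate from Lemma \ref{lem41} and \eqref{nu}.

Let $\beta\to\infty$. The left hand side of \eqref{trans} is bounded, so $\E(X/\rho^2)\to0$. We have $\nabla h=Y+z-(h-1)x$, and $Y\cdot x=h-1-z\cdot x$ tends to zero in $L^2$. Using Lemmas \ref{lem31} and \ref{lem32}, and then $\rho^2\ge2h|\nabla h|$, we obtain
\begin{align*}
J&=\E\frac{\nabla h\cdot X}{\rho^2}+o(1)=\E\frac{Y\cdot X}{\rho^2}+o(1)\\
&=\E\frac{Y\cdot\nabla h}{\rho^2}+o(1)\le\frac12\E|Y|+o(1).
\end{align*}
By Lemma \ref{lem41}, \eqref{nu} and \eqref{cases},
\[
\E|Y|\le(1+\eta)\sqrt{\frac\pi{2n}}\,\frac\beta2\,\E|Y|+o(1)\le(1+\eta)(1-\delta)\E|Y|+o(1).
\]
The choice $\eta=\delta$ gives $\E|Y|\to0$.

It follows that $\nabla h-z$ and $\rho^2-1-|z|^2$ tend to zero in $L^2$. By Lemma \ref{lem31}, \eqref{trans} becomes
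\[
(1+|z|^2-\alpha)\,|z|=o(1+|\alpha|).
\]
If $\alpha\le1$, the first factor is at least $|z|^2+\beta$. If $\alpha\ge2+\delta$, it is at most $-\delta+o(1)$ by Lemma \ref{lem35}. In both cases $z\to0$, and \eqref{split} gives $\sigma\to0$.
\end{proof}

\begin{lemma}\label{lem43}
$\E|Y|^2=o(\sigma^2)$, $|z|=(1+o(1))\sigma$, and $\alpha\to1$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and let $f=(|Y|-\eta)_+$. Then $\PP(f>0)\le2\sigma^2/\eta^2\to0$, and $|\nabla f|\le(C+2\nu)\mathbf 1_{\{f>0\}}$. By \eqref{iso} and \eqref{nu}, $\E f=o(\sigma^2)$. Hence $\PP(|Y|>2\eta)=o(\sigma^2)$.

Take $Y_1,Y_2$ from Lemma \ref{lem41} with parameter $1$. Where $|Y|\le2\eta$, we have $|Y|^2\le4\eta Y_1+4Y_2^2$. So \eqref{nu} gives $\E|Y|^2\le C\eta\sigma^2+o(\sigma^2)$, with $C$ independent of $\eta$. This proves the first claim, and \eqref{split} gives the second.

Next, $\E|\rho^2-1|\le C\|h-1\|_2+\sigma^2=o(\sigma)$. Using \eqref{tail2} on $\{h<\frac12\}$, we get
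\begin{equation}\label{lin}
\E(\nabla h/h^2)=z+o(\sigma),\qquad\E(X/\rho^2)=z+o(\sigma).
\end{equation}
Now \eqref{trans} gives $1-\alpha=o(1+|\alpha|)$, that is, $\alpha\to1$.
\end{proof}

By \eqref{cases}, we are left with $0\le\alpha\le1$ and $\alpha\to1$. The next inequality is contained in the proof of the main theorem of \cite{HI}. We include the short argument.

\begin{lemma}\label{lem44}
With $m=\E\rho^\alpha$, we have $n\,\E(\rho^{-\alpha}|\nabla h|^2)\le N|z|^2/m$.
\end{lemma}

\begin{proof}
The local Brunn-Minkowski inequality, see \cite{IM,HI}, says that for $\dd V=h\det A\dd x$ and smooth $f$,
\[
N\int f^2\dd V-N\frac{(\int f\dd V)^2}{\int\dd V}\le\int hA^{-1}(\nabla f,\nabla f)\dd V .
\]
Apply it to the components of $\rho^{-\alpha}X$ and sum. With $B=A(\nabla h,\nabla h)/\rho^2\ge0$, this gives
\[
N\E\rho^{2-\alpha}-N|z|^2/m\le\E\bigl[h\rho^{-\alpha}(\tr A+(\alpha^2-2\alpha)B)\bigr].
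\]
Integration by parts gives $\E(h\rho^{-\alpha}\tr A)=\E[\rho^{-\alpha}(Nh^2-|\nabla h|^2+\alpha hB)]$. Since $\alpha^2\le\alpha$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $e=z/|z|$, $t=x\cdot e$, $\varepsilon=|z|/m=(1+o(1))\sigma$, and
\[
W=\nabla h-\varepsilon\rho^\alpha\nabla t .
\]
By Lemma \ref{lem44} and $\E\nabla h=\frac Nnz$,
\[
\E(\rho^{-\alpha}|W|^2)\le\varepsilon^2\,\E\bigl[\rho^\alpha(\tfrac1n-t^2)\bigr].
\]
Here $\rho^\alpha=1+\alpha(h-1)+O((h-1)^2+|\nabla h|^2)$. Since $\Delta t^2=2-2nt^2$,
\[
n\,\E\bigl[h(t^2-\tfrac1n)\bigr]=\E(t\nabla t\cdot W)+\varepsilon\,\E[(\rho^\alpha-1)t(1-t^2)]=O(\|W\|_2+\sigma^2).
\]
Therefore $\|W\|_2^2\le C\sigma^2(\|W\|_2+\sigma^2)$, and so
\begin{equation}\label{W}
\|W\|_2\le C\sigma^2 .
\end{equation}
As $\PP(h<\frac34)\le C\sigma^2$, this implies $\E(|\nabla h|^2;h<\frac34)\le C\sigma^4$. Applying \eqref{iso} to $(\frac34-h)_+^2$, and then \eqref{tail1}, we get
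\begin{equation}\label{tail3}
\E(h^{-2};h<\tfrac12)\le C\sigma^4 .
\end{equation}

Since $\E(X/h^2)=(1-\frac1N)\E(\nabla h/h^2)$, the identity \eqref{trans} yields
\begin{equation}\label{cubic}
(1-\alpha)\,\E\frac{\nabla h\cdot e}{h^2}+\alpha\,\E\frac{|\nabla h|^2\,X\cdot e}{\rho^2h^2}=0 .
\end{equation}
The first term is nonnegative by \eqref{lin}. On $\{h\ge\frac12\}$ we have
\[
\frac{|\nabla h|^2}{\rho^2h^2}=\varepsilon^2(1-t^2)+O\bigl(\varepsilon^2|h-1|+\varepsilon^2|\nabla h|^2+\varepsilon|W|+|W|^2\bigr).
\]
The function $X\cdot e=t+|z|+Y\cdot e$ is bounded and tends to zero in $L^2$. By \eqref{W}, \eqref{tail3} and Lemma \ref{lem43}, the second mean in \eqref{cubic} equals
\[
\varepsilon^2\,\E[(1-t^2)X\cdot e]+o(\sigma^3)=(1+o(1))\sigma^3>0 .
\]
This contradiction proves the theorem.
\end{proof}

\section{Hypersurfaces of revolution}\label{sec5}

Let $q>0$. Consider a profile curve $(r,\zeta)$, where $r$ is the distance to the axis and $\zeta$ is the height. Write its outer normal as $(\sin\theta,-\cos\theta)$, and put
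\[
(r,\zeta)=\rho(\sin\varphi,-\cos\varphi),\quad\omega=\varphi-\theta,\quad h=r\sin\theta-\zeta\cos\theta=\rho\cos\omega .
\]
In arc length, Eq. \eqref{dMP} becomes
\begin{equation}\label{ode}
r'=\cos\theta,\qquad\zeta'=\sin\theta,\qquad\theta'=h\rho^{-\alpha}(r/\sin\theta)^{N-1}.
\end{equation}
With $\dd M=\sin^{N-1}\theta\dd\theta$, it follows that
\begin{equation}\label{ode2}
\dd\log\rho=\tan\omega\dd\varphi,\quad\dd\log h=\tan\omega\dd\theta,\quad\dd M=\rho^q\sin^{N-1}\varphi\dd\varphi .
\end{equation}
Our main tool is the quantity $Q=\rho^q\sin^N\varphi=r^N\rho^{1-\alpha}$, which satisfies
\begin{equation}\label{Q}
\dd M=\frac{Q\dd\varphi}{\sin\varphi},\qquad\dd Q=\Bigl(q\frac{\cos\theta}{\cos\omega}+(\alpha-1)\cos\varphi\Bigr)\dd M .
\end{equation}

For $a>0$, let $\mathcal C_a$ be the solution starting at $(0,-a)$ with $\theta=0$. To construct it, integrate the third equation of \eqref{ode2} to express $\theta$ in terms of the function $\rho(\varphi)$. The first equation then becomes a fixed point problem for $\rho$, which is a contraction on a short interval of $\varphi$. Initially $\dd\theta/\dd\varphi=a^{q/N}$.

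We continue $\mathcal C_a$ as long as $r>0$ and $\theta<\pi$. Its compact arcs depend continuously on $a$. Since $h'=\rho\,\theta'\sin\omega$ is a locally bounded multiple of $h$, we have $h>0$ along $\mathcal C_a$. So $\theta$ and $\varphi$ increase.

Suppose that $\mathcal C_a$ ends with $r=0$, $\theta=\pi$ and $\zeta>0$. Then $r^N=N\int_\theta^\pi\rho^\alpha h^{-1}|\cos\theta|\dd M$ near the end. Hence all principal radii have the same positive limit there, as they do at the start. So $\mathcal C_a$ generates a $C^2$ solution to Eq. \eqref{dMP}. Likewise, if $\zeta=0$ at $\theta=\pi/2$, reflection gives an even solution. For $a\ne1$ these solutions are non-constant.

\section{The case $q\ge n+(1+\delta)\sqrt{8n/\pi}$}\label{sec6}

Theorem \ref{thm2}(a) follows from the next two lemmas. The first uses a variational comparison, as in \cite{CCL}, but with a competitor far from the ball.

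\begin{lemma}
For large $n$ and $q\ge n+3\sqrt n$, there is a non-constant even solution.
\end{lemma}

\begin{proof}
For origin-symmetric $K$ with radial function $\rho_K$, let
\[
F(K)=\frac1q\log\E\rho_K^q-\E\log h_K .
\]
This functional is dilation invariant and vanishes at the unit ball $B$. Normalize a maximizing sequence by $\max h_K=1$. Then $\E\log h_K\ge\E\log|x_1|$, so $\E\rho_K^n\ge\E\rho_K^q$ stays away from zero. By Blaschke's selection theorem, a maximizer exists. By \cite[Section 5]{HLYZ}, its dual curvature measure is a multiple of $\PP$. So a dilate of it solves Eq. \eqref{dMP}.

For $K=B+[-e,e]$ with $e\in\uS$, we have $\E\log h_K\le\E|x\cdot e|\le n^{-1/2}$. By Jensen's inequality,
\[
\E\rho_K^q\ge\frac1{|B|}\int_{B+e}|y|^{q-n}\dd y\ge\Bigl(1+\frac n{n+2}\Bigr)^{\frac{q-n}2}.
\]
Thus $\sqrt n\,F(K)\ge\frac32\log2-1-o(1)>0$, and the maximizer is not a ball.
\end{proof}

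\begin{lemma}
Let $n\to\infty$ and $q=n+\beta$, with $\beta/\sqrt n\to b\in(\sqrt{8/\pi},\infty)$. Then there is a non-constant even solution for large $n$.
\end{lemma}

\begin{proof}
Every $\mathcal C_a$ reaches $\theta=\pi/2$. Otherwise it would have infinite length, with $r,\rho,h$ eventually increasing, and $\theta'$ would be bounded away from zero. Let $\zeta_0(a)$ be the height at $\theta=\pi/2$. It is continuous in $a$, and we show that it changes sign on $(1,\infty)$.

Fix $\ell>0$ and $a=1+\ell$. Put $t=-\cos\theta\in[-1,0]$, $y=\sqrt n\,t$, and
\[
\kappa=\frac{b\ell}{1+\ell^2},\qquad\Phi(y)=\int_{-\infty}^y(-u-\kappa)e^{-u^2/2}\dd u .
\]
The function $\Phi$ increases up to $y=-\kappa$ and then decreases, and $\Phi(0)=1-\kappa\sqrt{\pi/2}$.

\emph{Step 1.} Let $S=r/\sin\theta$, $k=\zeta-St$, and $\mu=1/(S\theta')$. Then $h=S+kt$, and \eqref{ode} gives
\[
k_t=\frac{S(\mu-1)}{1-t^2},\quad S_t=-tk_t,\quad(\log\mu)_t=-k\Bigl(\frac{\beta S\mu}{\rho^2}+\frac1h\Bigr)+\frac{Nt(\mu-1)}{1-t^2}.
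\]
At $t=-1$ we have $\mu=1$, $S=a^{-(1+\beta)/N}\to1$, and $k=S-a\to-\ell$. As long as $|S-1|\le\frac12$, $|k+\ell|\le\frac\ell2$ and $\mu\le2$, the first term in $(\log\mu)_t$ lies in $(0,C_1\sqrt n]$, with $C_1=C_1(b,\ell)$. Then
\[
0\le\mu-1\le\frac{C_1\sqrt n\,(1-t^2)}{N|t|},
\]
because the upper bound increases with $t$, and $\mu$ decreases whenever it is violated.

Let $T=2C_1+1$. For $y\le-T$ we get $\mu<2$, and $k,S$ vary by $O(\log n/\sqrt n)$. So $S=1+o(1)$ and $k=-\ell+o(1)$, uniformly for $y\le-T$.

\emph{Step 2.} For $-T\le y\le0$, and as long as $\zeta\le0$, the relation $\dd r/\dd\zeta=\cot\theta$ shows that $r$ and $h$ are $1+o(1)$. By \eqref{ode},
\begin{equation}\label{speed}
\frac{c}{\sqrt n\,Q}\le\frac{\dd\zeta}{\dd y}\le\frac{C}{\sqrt n\,Q}
\end{equation}
there. By \eqref{Q}, for all $y\le0$,
\begin{equation}\label{Qy}
\frac{\dd Q}{\dd y}=\Bigl(-\frac qn\,\frac{y\rho}h+\frac{1+\beta}{\sqrt n}\,\frac\zeta\rho\Bigr)\Bigl(1-\frac{y^2}n\Bigr)^{\frac{N-2}2}.
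\end{equation}
Step 1 and dominated convergence give $Q(-T)\to\sqrt{1+\ell^2}\,\Phi(-T)$. Afterwards $Q=\sqrt{1+\ell^2}\,\Phi+O(\eta)+o(1)$, as long as $|\zeta+\ell|\le\eta$.

Suppose that $\Phi(y_0)>0$ for some $y_0\in[-1,0]$. Then $\Phi>0$ on $[-T,y_0]$. For small $\eta$, $Q$ thus stays away from zero, and \eqref{speed} shows that $\zeta=-\ell+o(1)$ on all of $[-T,y_0]$. For large $\ell$ we have $\Phi(0)>0$, and therefore $\zeta_0(1+\ell)<0$.

\emph{Step 3.} Since $b/2>\sqrt{2/\pi}$, we can also choose $\ell$ so that $\kappa$ is slightly larger than $\sqrt{2/\pi}$. Then $\Phi(0)<0<\Phi(-\frac14)$. Suppose that $\zeta_0(1+\ell)\le0$ along a subsequence.

At $y=-\frac14$, Step 2 gives $\zeta=-\ell+o(1)$ and $Q\le C$. On $[-\frac14,0]$ we have $\sqrt n\,\dd r/\dd\zeta\le\frac14+o(1)$. As $Q=r^N\rho^{1+\beta}$, on this interval
\[
\frac{\log Q}{\sqrt n}\le\frac{\zeta+\ell}4+\frac b2\log\frac{1+\zeta^2}{1+\ell^2}+o(1)\le-\Bigl(\frac\kappa2-\frac14\Bigr)(\zeta+\ell)+o(1).
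\]
So for each $\eta>0$, we have $Q\le e^{-c\eta\sqrt n}$ where $\zeta\ge-\ell+\eta$. By \eqref{speed}, the set of such $y$ has length $o(1)$. Hence $\zeta\to-\ell$ for each $y<0$, and \eqref{Qy} gives $Q(0)\to\sqrt{1+\ell^2}\,\Phi(0)<0$. This is impossible. Thus $\zeta_0(1+\ell)>0$, and $\zeta_0$ has a zero in $(1,\infty)$.
\end{proof}

\section{The case $0<q\le n-C_0n/\log n$}\label{sec7}

Here $C_0\ge2$ is an absolute constant to be fixed in Lemma \ref{lem73}, and $n$ is large independently of $q$. In particular $q/N\le1-1/\log n$. Put
\[
\omega_0=n^{-1/10},\quad\theta_1=\frac\pi2-\frac2{\sqrt n},\quad\theta_2=\frac\pi2-\frac1{\sqrt n},\quad\varphi_1=\pi-n^{-1/4}.
\]

Let $0<a<1$. The derivative $\dd\theta/\dd\varphi=\rho^q(\sin\varphi/\sin\theta)^{N-1}$ is initially less than $1$. At a point where it equals $1$ and $0<\omega\le\omega_0$, its logarithmic derivative with respect to $\varphi$ is
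\[
q\tan\omega-\frac{(N-1)\sin\omega}{\sin\varphi\sin\theta}<0 .
\]
Hence $\dd\theta/\dd\varphi<1$ up to and including the first point where $\omega=\omega_0$. On this arc $Q\le1$ and $a\le\rho\le2a$.

Let $\theta_*(a)$ be the value of $\theta$ at the first point where $\omega=\omega_0$ or $\theta=2\pi/3$. It is continuous in $a$ by transversality, and equals $2\pi/3$ for $a$ near $1$. By \eqref{ode2}, it tends to $0$ as $a\to0$. So there is an interval $[a_1,a_2]\subset(0,1)$ on which
\[
\theta_1=\theta_*(a_1)\le\theta_*(a)\le\theta_*(a_2)=\pi/2 .
\]
From now on $a\in[a_1,a_2]$. The next lemma says that $\mathcal C_a$ continues almost along a straight line.

\begin{lemma}\label{lem71}
$\mathcal C_a$ reaches $\varphi=\varphi_1$. Between $\theta=\theta_*$ and this point, we have $Q\le e^{-\sqrt n}$ and $\theta-\theta_*=o(n^{-1/2})$.
\end{lemma}

\begin{proof}
Let $\varphi_*=\theta_*+\omega_0$ and $\psi=\varphi-\pi/2$. We have $\omega\le\omega_0$ for $\varphi\le\varphi_*$, and $\omega\le\psi+2/\sqrt n$ for $\varphi\ge\varphi_*$. So for $\varphi_*-n^{-1/5}\le\varphi\le\varphi_1$, we have $\psi\ge\omega_0/2$ and $\tan\omega\le(1+Cn^{-1/10})\tan\psi$. Thus
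\[
\frac{\dd\log Q}{\dd\varphi}=q\tan\omega-N\tan\psi\le-\frac{N\omega_0}{4\log n}.
\]
This gives $Q\le e^{-\sqrt n}$ on $[\varphi_*,\varphi_1]$. By \eqref{Q}, $M$ increases there by at most $Cn^{1/4}e^{-\sqrt n}$, which gives the bound on $\theta$. Finally, $\omega$ stays in a compact subset of $(0,\pi/2)$, so the curve exists up to $\varphi_1$.
\end{proof}

Beyond $\varphi_1$ we have $\zeta\ge\rho/2$. Let $\mathcal A$ be the set of $a\in[a_1,a_2]$ such that $\theta\to\pi$ along $\mathcal C_a$. By \eqref{Q}, $\dd Q\le-\frac12(\alpha-1)\dd M$ when $\varphi\ge\varphi_1$ and $\theta\ge\pi/2$. Since $Q>0$ and $\alpha/\sqrt n$ is large, every $a\in\mathcal A$ satisfies
\begin{equation}\label{nec}
Q\ge1\quad\text{wherever }\ \varphi\ge\varphi_1\ \text{ and }\ 0\le\theta-\pi/2\le n^{-1/2}.
\end{equation}
By Lemma \ref{lem71}, $a_2\notin\mathcal A$.

\begin{lemma}\label{lem72}
If $\mathcal C_a$ has infinite length, then $\theta\to\pi/2$ and $\liminf Q=0$ along it. Moreover, $\mathcal A$ is closed.
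\end{lemma}

\begin{proof}
Let $\varepsilon=\pi/2-\theta$ and $u=q\log h$. For any $a\in[a_1,a_2]$, consider the part of $\mathcal C_a$ where $\varphi\ge\varphi_1$ and $\varepsilon>0$. There $\sin\omega\ge\frac12$ and $\sin\varphi\ge\max(\cos\omega,\cos\theta)$. Also $h\ge a_1$, since $h$ has been increasing from the start. From
\begin{equation}\label{Qh}
Q=h^q\Bigl(\frac{\sin\varphi}{\cos\omega}\Bigr)^q\sin^{\alpha-1}\varphi
\end{equation}
we obtain $q\log a_1\le u\le\log Q+\alpha\log(2/\varepsilon)$. By \eqref{ode2} and \eqref{Q}, $\dd Q\le2\varepsilon\dd u$.

Take a compact arc of this part, starting with values $\varepsilon_0,Q_0$, and let $\bar Q$ be the maximum of $Q$ on it. Integration by parts gives
\[
\bar Q\le Q_0+2\varepsilon_0(\log\bar Q)_++C'\varepsilon_0\log(2/\varepsilon_0),
\]
where $C'$ depends only on $n,q,a_1$. As $\varepsilon_0\le2/\sqrt n$, this implies
\begin{equation}\label{Qbar}
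\bar Q\le2Q_0+2C'\varepsilon_0\log(2/\varepsilon_0).
\end{equation}

Suppose that $\mathcal C_a$ has infinite length. Then $\theta<\pi/2$ throughout, since otherwise $r$ would reach zero. So $\rho\to\infty$ and $\omega\to\pi/2$. Since $Q$ is bounded, $\varphi\to\pi$ and $\theta\to\pi/2$. The finiteness of $\int Q\dd\varphi/\sin\varphi$ gives $\liminf Q=0$.

We can therefore choose a starting point at which the right hand side of \eqref{Qbar} is less than $1$. This persists for nearby parameters, and by \eqref{nec} they do not belong to $\mathcal A$.

For any other $a\notin\mathcal A$, the curve ends at finite length with $r=0$, $\zeta>0$ and $\pi/2<\theta<\pi$. The system \eqref{ode} is regular there and $r'<0$. So nearby curves end in the same way.
\end{proof}

\begin{lemma}\label{lem73}
If $C_0$ is large enough, then $a_1\in\mathcal A$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem72}, $\mathcal C_{a_1}$ reaches $\theta_2$. Let $\Lambda$ be a large absolute constant, and $C_0=4(5\Lambda+3)$. We claim that $u=q\log h$ increases by more than $\Lambda N$ on $[\theta_1,\theta_2]$.

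Suppose not. Since $h(\theta_1)\le2$, we have $h^q\le e^{(\Lambda+1)N}$ on this interval. Put $B=2\Lambda N/q$. By \eqref{ode2}, the set of $\theta$ where $\tan\omega>B\sqrt n$ has length at most $1/(2\sqrt n)$. By Lemma \ref{lem71}, the set where $\varphi\le\varphi_1$ has length $o(n^{-1/2})$. On the rest of $[\theta_1,\theta_2]$,
\[
\frac{\sin\varphi}{\cos\omega}=\sin\theta+\tan\omega\cos\theta\le1+2B,
\]
and \eqref{Qh} gives
\[
\frac{\dd M}{\dd\varphi}=\frac Q{\sin\varphi}\le e^{(5\Lambda+1)N}n^{-(\alpha-2)/4}\le e^{-n}.
\]
So the rest also has length $o(n^{-1/2})$. As $\theta_2-\theta_1=n^{-1/2}$, the claim follows.

On $[\theta_1,\theta_2]$, \eqref{Q} gives $\dd Q\ge\cos\theta\sin^{N-1}\theta\dd u-N\dd M$. Beyond $\theta_2$ it gives $\dd Q\ge-2N\dd M$, because $h\ge\zeta|\cos\theta|\ge\frac12\rho|\cos\theta|$ when $\theta>\pi/2$. Since $\int_0^\pi\dd M\le C/\sqrt n$, we obtain
\[
Q\ge(c\Lambda-C)\sqrt n\ge1\quad\text{for }\ \theta\ge\theta_2,
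\]
with absolute constants $c,C$, once $\Lambda$ is large. By Lemma \ref{lem72} the curve has finite length, and it cannot end with $r=0$. So it ends with $\theta=\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}\textup{(b)}]
The set $\mathcal A$ is closed and nonempty, and $a=\max\mathcal A$ is less than $a_2$. The curve $\mathcal C_a$ ends with $\theta=\pi$ and $h=\zeta>0$.

Suppose that $r>0$ at its end. Then \eqref{ode}, written with $\theta$ as the independent variable, is regular up to $\theta=\pi$. So nearby parameters belong to $\mathcal A$, against the choice of $a$.

Hence $r=0$ at the end, and by Section \ref{sec5}, $\mathcal C_a$ generates a solution. It is not even, because $\zeta>0$ at $\theta=\pi/2$.
\end{proof}

\end{document}
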